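\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{defin}[lemma]{Definition}
\newtheorem{assmp}[lemma]{Assumption}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\dd}{\mathsf d}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Non-gradient energy exchange processes and\\ macroscopic fluctuation theory for a Hamiltonian chain}
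\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a full dynamical large deviation principle, with matching bounds, for a class of one-dimensional diffusions that exchange energy between neighboring sites. No gradient or degree-preserving property is assumed, the noise degenerates at zero energy, and the invariant measures have only exponential tails. The rate function is the action of macroscopic fluctuation theory with the Green--Kubo mobility, extended to paths on which energy condenses at points of infinite temperature. The class contains the diffusion that Dolgopyat and Liverani obtained from weakly coupled geodesic flows. It follows that macroscopic fluctuation theory holds, on any finite time interval and arbitrarily far from equilibrium, for an isolated Hamiltonian chain whose coupling vanishes sufficiently fast with its length. The proof uses no spectral gap estimate.
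\end{abstract}

\section{Introduction}

One aim of non-equilibrium statistical mechanics is to compute the probability that a large system follows an atypical history. Macroscopic fluctuation theory (MFT) \cite{MFT} proposes a universal answer for diffusive systems. In a chain of $N$ sites, a history with density $\rho$ and current $j$ should have probability about $e^{-NI}$, where $I$ is the cost of the initial profile plus
\begin{equation}\label{eq:mft}
\frac14\int_0^T\!\!\int_0^1\frac{(j+D(\rho)\partial_u\rho)^2}{\sigma(\rho)}\,du\,dt .
\end{equation}
The microscopic dynamics enters only through the diffusivity $D$ and the mobility $\sigma$. The formula is meant to describe heat conduction in mechanical systems, but its rigorous derivations concern stochastic models.
\medskip

Franceschini, Gon\c calves, Hayashi and Sasada \cite{FGHS} recently gave a common proof of the hydrodynamic limit for conservative processes whose generators preserve polynomials of degree at most two. They point out how little is known about energy exchange models, and they pose the dynamical large deviation principle (LDP) for their examples as an open problem. Degree preservation makes the current a gradient and the macroscopic equation linear. The energy exchange processes that come from chaotic mechanical systems lack this structure. The basic example is due to Dolgopyat and Liverani \cite{DL}. They showed that the energies of finitely many weakly coupled geodesic flows converge to a degenerate diffusion, reversible for products of gamma distributions.
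\medskip

We prove the dynamical LDP for a class of diffusions that contains this example (Theorem \ref{thm:ldp}). Apart from smoothness, the only hypothesis on the exchange coefficient is a two-sided bound. The upper and lower bounds agree on all paths. The rate function is \eqref{eq:mft}, with one addition: the energy may have a singular part, provided that this part lies where the inverse temperature vanishes. Together with \cite{DL}, this gives MFT for a Hamiltonian chain in which only the initial condition is random (Theorem \ref{thm:ham}). We know of no earlier derivation of \eqref{eq:mft} from an interacting Hamiltonian dynamics.
\medskip

Dynamical LDPs for gradient systems go back to \cite{DV,KOV}. The closest results to ours are those of Quastel \cite{Qu}, for Varadhan's uniformly elliptic non-gradient model \cite{Va}, and of Bertini, Faggionato and Gabrielli \cite{BFG}, for non-gradient lattice gases. Both rely on a diffusive spectral gap. For gradient energy exchange models, the rate function was derived in \cite{BGL,PRV} under an unproved replacement estimate. Heydecker \cite{He} proved a restricted lower bound for the Kipnis--Marchioro--Presutti model and found pathological paths in dimension at least two. For diffusions of our type, Liverani, Olla and Sasada \cite{LOS} treat equilibrium fluctuations under hypotheses, including a spectral gap, that they leave open for the model of \cite{DL}; see also \cite{Ol,BS}. On the deterministic side, \cite{CLO} derives the heat equation for the mean energy of a chaotically forced harmonic chain, and \cite{BGSS} obtains large deviations from the Boltzmann equation for hard spheres over short times.
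\medskip

Our proof has four parts. First, we show that the mobility is given by both a Dirichlet and a Thomson principle. We follow Varadhan's scheme for closed forms \cite{Va,KL}, but we truncate the potential, so that an $L^1$ Poincar\'e inequality can replace the spectral gap. Dual formulas of this kind appear for exclusion processes in \cite{LOV,FGW}. Second, for the upper bound we condition on the deviation and split the entropy symmetrically in time. This uses F\"ollmer's time reversal \cite{Fo}, in the spirit of \cite{Fa,Ma}. One integration by parts, which compares a site with a macroscopic block, then gives local equilibrium and locates the singular part. Third, for the lower bound we construct the one-time laws and currents explicitly and test the Hamilton--Jacobi equation against them. No hydrodynamic limit of a perturbed process is needed. Finally, we approximate every path of finite cost by smooth ones, adding a constant first to the density and then, in the classical mass coordinate, to its reciprocal.
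\medskip

The results have three limitations. They are one-dimensional. The threshold on the Hamiltonian coupling is not explicit, because the convergence in \cite{DL} has no rate. Our mobilities are sublinear, so the models of \cite{FGHS} with quadratic mobility are outside the class.

\subsection*{Organization of the paper}
Section \ref{sec:results} defines the processes and states the general results. Section \ref{sec:ham} applies them to the Hamiltonian chain. The two variational formulas are proved in Section \ref{sec:forms}, and the approximation by smooth paths in Section \ref{sec:approx}. Section \ref{sec:proof} proves the LDP. Appendix \ref{app:dyn} constructs the dynamics, and Appendix \ref{app:zero} identifies the path of zero cost.

\section{Models and results}\label{sec:results}

\subsection{General setting}
Fix $\gamma>1$ and $T>0$. The state space is $\mathscr X_N=(0,\infty)^N$, and $\eta_x$ is the energy at site $x$. The bond $x$ joins the sites $x$ and $x+1$. With $\partial_x=\partial/\partial\eta_x$, put
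\[
\nabla_x=\partial_{x+1}-\partial_x,\qquad
\nabla_x^*=-\nabla_x+(\gamma-1)\Big(\frac1{\eta_x}-\frac1{\eta_{x+1}}\Big).
\]
Let $\nu_\rho$ be the product, over $\mathbb Z$ or over a finite interval, of gamma distributions with shape $\gamma$ and mean $\rho$. Its expectation is $E_\rho$, and we abbreviate $\nu=\nu_\gamma$ and $E=E_\gamma$. The operator $\nabla_x^*$ is the formal adjoint of $\nabla_x$ for every $\nu_\rho$. These adjoints commute with each other. We study the generator
\begin{equation}\label{eq:gen}
L_N=-\sum_{x=1}^{N-1}\nabla_x^*\,a_x\nabla_x,\qquad a_x=a(\eta_x,\eta_{x+1}).
\end{equation}

\begin{assmp}\label{ass}
The function $a$ is smooth on $(0,\infty)^2$, and for some $\theta\in(0,1)$ and $K\ge1$,
\[
K^{-1}\frac{rs}{(r+s)^{1+\theta}}\le a(r,s)\le K\frac{rs}{(r+s)^{1+\theta}} .
\]
\end{assmp}

This is assumed throughout. It gives $a(r,s)\le K(r\wedge s)^{1-\theta}$. Since $\gamma>1$, it also gives, for $i=0,1$ and $1\le q<\gamma$,
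\begin{gather}
E[a_0\eta_i^{-2}]<\infty,\qquad E[a_0^{-q}]<\infty,\label{eq:mom}\\
E[a_0\,|\,\eta_i]\le \frac{C\eta_i}{(1+\eta_i)^{1+\theta}},\qquad
E[a_0^{-1}\,|\,\eta_i]\le \frac{C(1+\eta_i)^{1+\theta}}{\eta_i}.\label{eq:A2}
\end{gather}
Let $\eta(t)$ be the diffusion generated by $N^2L_N$. It stays in $\mathscr X_N$, conserves $\sum_x\eta_x$, and is reversible for each $\nu_\rho$; see Appendix \ref{app:dyn}.

\subsection{Variational formulas for the mobility}
For a finite interval $\Lambda\subset\mathbb Z$, let $\cC_\Lambda=C_c^\infty((0,\infty)^\Lambda)$, and let $\cC$ be the linear span of these spaces. Shifts act by $(\tau_x\eta)_z=\eta_{z+x}$ and $\tau_xF=F\circ\tau_x$. For $F\in\cC$ put
\[
\dd F=\sum_x\tau_{-x}\nabla_xF=\nabla_0\sum_x\tau_xF .
\]
The space $\cZ$ of \emph{cycles} is the linear span of the functions
\begin{equation}\label{eq:cycle}
c=\tau_{-x}\nabla_y^*\Phi-\tau_{-y}\nabla_x^*\Phi,\qquad \Phi\in\cC_\Lambda,\quad x,y\text{ bonds inside }\Lambda .
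\end{equation}
Both $\dd F$ and $c$ are bounded, continuous and local. The mobility is defined by the variational form of the Green--Kubo formula,
\begin{equation}\label{eq:dirichlet}
\sigma(\rho)=\inf_{F\in\cC}E_\rho\big[a_0(1+\dd F)^2\big].
\end{equation}

\begin{thm}\label{thm:dual}
The function $\sigma$ is continuous, $C^{-1}\rho^{1-\theta}\le\sigma(\rho)\le C\rho^{1-\theta}$, and
\begin{equation}\label{eq:thomson}
\frac1{\sigma(\rho)}=\inf_{c\in\cZ}E_\rho\big[a_0^{-1}(1+c)^2\big].
\end{equation}
\end{thm}

\subsection{Large deviations}
Let $\cM$ be the space of finite positive measures on $[0,1]$, with a bounded metric $d$ for the weak topology. We give $C([0,T],\cM)$ the uniform metric. For a path $\pi$, we write $\rho(t,\cdot)$ for the density of the absolutely continuous part of $\pi_t$. The empirical energy is
\[
\pi_t^N=\frac1N\sum_{x=1}^N\eta_x(t)\,\delta_{x/N}.
\]

\begin{defin}\label{def:adm}
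A path $\pi\in C([0,T],\cM)$ is admissible if the following hold.
\begin{itemize}
\item[\textnormal{(i)}] For a.e.\ $t$ there is an absolutely continuous $\beta(t,\cdot):[0,1]\to[0,\infty)$ such that
\begin{equation}\label{eq:constraint}
\beta(t,u)\,\pi_t(du)=\gamma\,du ,
\end{equation}
and $\cE(\pi)=\iint\sigma(\rho)(\partial_u\beta)^2\,du\,dt$ is finite.
\item[\textnormal{(ii)}] There is $j\in L^1([0,T]\times[0,1])$ such that $\pi_t(G)-\pi_0(G)=\int_0^t\!\int_0^1G'j\,du\,ds$ for all $t$ and all $G\in C^1([0,1])$, and $\cK(\pi)=\iint j^2/\sigma(\rho)\,du\,dt$ is finite.
\end{itemize}
\end{defin}

Condition \eqref{eq:constraint} says that the inverse temperature $\beta$ equals $\gamma/\rho$ a.e., and that the singular part of $\pi_t$ is carried by $\{\beta=0\}$. In (ii), the total energy is constant and $j=-\partial_t\pi_t([0,u])$. Thus an LDP for $\pi^N$ also describes the integrated current.

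Fix a continuous profile $\rho_*:[0,1]\to(0,\infty)$ and put $\beta_*=\gamma/\rho_*$. Let $\mu_N$ be the product of gamma distributions with shape $\gamma$ and means $\rho_*(x/N)$. For admissible $\pi$ define
\begin{equation}\label{eq:rate}
I(\pi)=\pi_0(\beta_*)-\gamma-\gamma\int_0^1\log\frac{\rho(0,u)}{\rho_*(u)}\,du
+\frac14\int_0^T\!\!\int_0^1\frac{(j-\sigma(\rho)\partial_u\beta)^2}{\sigma(\rho)}\,du\,dt ,
\end{equation}
and let $I(\pi)=\infty$ otherwise. The last term is \eqref{eq:mft}, with the Einstein relation $D(\rho)=\gamma\sigma(\rho)/\rho^2$.

\begin{thm}\label{thm:ldp}
Let $\eta(0)$ have law $\mu_N$. Then $I$ has compact level sets, and for every open set $O$ and closed set $\mathcal A$ in $C([0,T],\cM)$,
\[
\liminf_{N\to\infty}\frac1N\log\PP(\pi^N\in O)\ge-\inf_OI,\qquad
\limsup_{N\to\infty}\frac1N\log\PP(\pi^N\in\mathcal A)\le-\inf_{\mathcal A}I .
\]
\end{thm}

\begin{rem}
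Singular measures cannot be left out. If $(1+\theta)^{-1}<\lambda<1$, the constant path $\delta_{1/2}+|u-\frac12|^{-\lambda}du$ has finite cost. On the other hand, $I$ vanishes at exactly one path. It is the admissible solution of $\partial_t\rho=\partial_u(D(\rho)\partial_u\rho)$ with insulated ends and initial profile $\rho_*$; see Appendix \ref{app:zero}.
\end{rem}

\section{A Hamiltonian example}\label{sec:ham}

Let $\mathsf M$ be a smooth closed connected Riemannian manifold of dimension $n\ge3$, with strictly negative sectional curvature. Let $V\in C^\infty(\mathsf M^2)$ be symmetric and not of the form $W(q)+W(q')$, so that it does couple its arguments. On $(T^*\mathsf M)^N$ consider the flow of
\[
H_{N,\varepsilon}=\sum_{x=1}^Ne_x+\varepsilon\sum_{x=1}^{N-1}V(q_x,q_{x+1}),\qquad e_x=\tfrac12|p_x|^2 .
\]
The initial law has density proportional to $\exp(-\sum_x\beta_*(x/N)e_x)$ with respect to Liouville measure. Put $\gamma=n/2$ and
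\[
\pi_t^{N,\varepsilon}=\frac1N\sum_{x=1}^Ne_x(\varepsilon^{-2}N^2t)\,\delta_{x/N}.
\]

\begin{thm}\label{thm:ham}
There are a constant $\kappa=\kappa(\mathsf M,V)\in(0,\infty)$ and numbers $\bar\varepsilon_N>0$ with the following property. If $0<\varepsilon_N\le\bar\varepsilon_N$, then $\pi^{N,\varepsilon_N}$ satisfies the LDP in $C([0,T],\cM)$ with speed $N$ and good rate function \eqref{eq:rate}, where
\[
\sigma(\rho)=\kappa\rho^{1/2},\qquad D(\rho)=\gamma\kappa\rho^{-3/2}.
\]
\end{thm}

Let $g^t$ be the geodesic flow on the unit tangent bundle and $\mathsf X$ its generator. Let $\xi,\xi'$ be independent uniform points of this bundle, with expectation $\mathbf E$. Functions on $\mathsf M$ are lifted to the bundle. We use Theorem 1 of \cite{DL}, in the form for finite graphs given in Section 2 of that paper, with the variance computed in its Sections 5 and 6. It states the following. Fix $N$ and positive initial energies, and take independent uniform positions and directions. Then, as $\varepsilon\to0$, the process $(e_x(\varepsilon^{-2}t))_x$ converges in law, uniformly on bounded time intervals, to the diffusion \eqref{eq:gen} with $\gamma=n/2$ and
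\begin{equation}\label{eq:aDL}
a(r,s)=r\int_\R\mathbf E\big[\mathsf X_1V(g^{\sqrt{2r}\,t}\xi,g^{\sqrt{2s}\,t}\xi')\;\mathsf X_1V(\xi,\xi')\big]\,dt .
\end{equation}
Here $\mathsf X_1$ acts on the first argument. The behavior of $a$ at small ratios $r/s$ is given in \cite{DL}. We need bounds at all ratios, so we include a proof.

\begin{lemma}\label{lem:DL}
The coefficient \eqref{eq:aDL} is homogeneous of degree $1/2$ and satisfies Assumption \ref{ass} with $\theta=1/2$.
\end{lemma}

\begin{proof}
Write $V=V_0+W(q)+W(q')$, where $V_0\ne0$ has mean zero in each variable. In \eqref{eq:aDL} the cross terms vanish, and the term containing only $W$ is the integral of a derivative of a decaying function. So we may replace $V$ by $V_0$.

Let $\Gamma(t_1,t_2)=\mathbf E[V_0(g^{t_1}\xi,g^{t_2}\xi')V_0(\xi,\xi')]$. Correlations of $C^1$ functions under $g^t$ decay exponentially \cite{Li}. Applying this in the variable with the larger $|t_i|$ shows that $\Gamma$ and all its derivatives decay exponentially. Since $\Gamma$ is positive definite, $\Gamma(t)=\int e^{ik\cdot t}\widehat\Gamma(k)\,dk$ with a Schwartz function $\widehat\Gamma\ge0$. The integrand of \eqref{eq:aDL} is $-\partial_1^2\Gamma(\sqrt{2r}\,t,\sqrt{2s}\,t)$, so Fourier inversion gives
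\[
a(r,s)=4\pi rs\int_\R k^2\,\widehat\Gamma(k\sqrt{2s},-k\sqrt{2r})\,dk .
\]
The integral is smooth on $(0,\infty)^2$, continuous on $[0,\infty)^2\setminus\{0\}$, and homogeneous of degree $-3/2$. It is everywhere positive if $\widehat\Gamma(0)>0$. It remains to prove this last inequality.

For smooth mean-zero functions on $\mathsf M$ put $B(W,W')=\int_\R\mathbf E[W(g^t\xi)W'(\xi)]\,dt$. If $B(W,W)=0$, then $\int_0^tW\circ g^s\,ds$ is bounded in $L^2$, so $W$ is an $L^2$ coboundary. By Liv\v sic's regularity theorem \cite{Lv} it is a continuous coboundary, and so it integrates to zero over every closed geodesic. In negative curvature this forces $W=0$ \cite{CS}.

Define $B_2$ in the same way, with two independent times, on smooth functions on $\mathsf M^2$ with mean zero in each variable. This form is symmetric and nonnegative, and $B_2(V_0,V_0)=(2\pi)^2\widehat\Gamma(0)$. Suppose that this number is zero. Given $W'$, put $W(q)=B(V_0(q,\cdot),W')$. By Cauchy--Schwarz, $B(W,W)=B_2(V_0,W\otimes W')=0$, so $W=0$. Taking $W'=V_0(q,\cdot)$ gives $V_0(q,\cdot)=0$ for every $q$, a contradiction.
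\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ham}]
The initial energies have law $\mu_N$, and the positions and directions are uniform and independent of them. Integrating the theorem of \cite{DL} over the energies shows that $\pi^{N,\varepsilon}\to\pi^N$ in law for fixed $N$. Choose $\bar\varepsilon_N$ so that the Prokhorov distance between these laws is less than $e^{-N^2}$ for $\varepsilon\le\bar\varepsilon_N$. By Strassen's coupling theorem, $\pi^{N,\varepsilon_N}$ and $\pi^N$ are then exponentially equivalent. The LDP follows from Lemma \ref{lem:DL}, Theorem \ref{thm:ldp} and \cite[Theorem 4.2.13]{DZ}. A dilation in \eqref{eq:dirichlet} gives $\sigma(\rho)=\sigma(1)\rho^{1/2}$.
\end{proof}

\section{Closed forms and proof of Theorem \ref{thm:dual}}\label{sec:forms}

By \eqref{eq:mom}, $L^2(a_0\nu_\rho)$ embeds continuously in $L^1(\nu_\rho)$. Call $\zeta\in L^2(a_0\nu_\rho)$ \emph{closed} if $E_\rho[\zeta c]=0$ for all $c\in\cZ$. With $\zeta_x=\tau_x\zeta$, this means that $E_\rho[\zeta_x\nabla_y^*\Phi]=E_\rho[\zeta_y\nabla_x^*\Phi]$ for $\Phi,x,y$ as in \eqref{eq:cycle}. Constants and the functions $\dd F$ are closed. Also $E_\rho[\dd F]=0$, because $\sum_x\nabla_xF=0$. Hence
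\begin{equation}\label{eq:pair}
E_\rho[(1+c)(1+\dd F)]=1\qquad(c\in\cZ,\ F\in\cC).
\end{equation}

\subsection{An $L^1$ Poincar\'e inequality}
Write $S_\Lambda=\sum_{x\in\Lambda}\eta_x$.

\begin{lemma}\label{lem:cheeger}
Let $\Lambda$ be a finite interval, and let $E^S$ be expectation under $\nu$ given $S_\Lambda=S$. For every $g\in W^{1,1}_{\rm loc}$ on the open simplex $\{S_\Lambda=S\}$,
\[
E^S|g-E^Sg|\le CS|\Lambda|^{-1/2}\sum_xE^S|\nabla_xg| ,
\]
where the sum is over bonds inside $\Lambda$. In particular $g$ is integrable if the right side is finite.
\end{lemma}

\begin{proof}
The gamma law is log-concave, so its Cheeger constant is positive. By Bobkov and Houdr\'e \cite{BH}, its powers satisfy $E|G-EG|\le CE[(\sum_z(\partial_zG)^2)^{1/2}]$ with $C$ independent of the dimension. This extends to $W^{1,1}_{\rm loc}$ by truncation, the cutoffs \eqref{eq:cutoff} and mollification. Apply it to $G(\eta)=g(S\eta/S_\Lambda)$. We have
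\[
|\partial_zG(\eta)|\le\frac S{S_\Lambda}\sum_x|\nabla_xg|(S\eta/S_\Lambda).
\]
To conclude, note that $S_\Lambda$ is independent of $\eta/S_\Lambda$ and that $E[1/S_\Lambda]=1/(\gamma|\Lambda|-1)$.
\end{proof}

\subsection{Characterization of closed forms}

\begin{prop}\label{prop:closed}
Every closed $\zeta$ is a limit in $L^2(a_0\nu_\rho)$ of functions $p+\dd F$, with $p\in\R$ and $F\in\cC$.
\end{prop}

\begin{proof}
After a dilation we may take $\nu_\rho=\nu$. If the claim fails, there is a closed $\zeta$ with
\begin{equation}\label{eq:orth}
E[a_0\zeta^2]=1,\qquad E[a_0\zeta]=0,\qquad\sum_xE[a_x\zeta_x\nabla_xF]=0\quad(F\in\cC).
\end{equation}
By Lemma \ref{lem:core}, the last identity holds for every bounded local $F$ such that $\nabla_xF\in L^2(a_x\nu)$ for all $x$.

\emph{Step 1: a bounded potential.} Fix an integer $A\ge1$ and let $\ell\to\infty$. Put $n=A\ell$ and $\Lambda=[-n-2\ell,n+2\ell]$. The constants $C$ and $c_0$ below depend on neither $A$ nor $\ell$.

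For bonds inside $\Lambda$, the functions $\zeta_x^\Lambda=E[\zeta_x\,|\,\eta_z,z\in\Lambda]$ are locally square integrable, and $\nabla_y\zeta_x^\Lambda=\nabla_x\zeta_y^\Lambda$ as distributions. The $\nabla_x$ are coordinate vector fields on each simplex $\{S_\Lambda=S\}$, which is convex. By the Poincar\'e lemma, on almost every simplex there is $g$ with $\nabla_xg=\zeta_x^\Lambda$. Normalize it by $E^Sg=0$. Since $E[S_\Lambda|\zeta_x|]\le E[S_\Lambda^2/a_x]^{1/2}\le Cn$, Lemma \ref{lem:cheeger} gives $E|g|\le Cn^{3/2}$. Put
\[
\hat g=n^{3/2}\tanh(n^{-3/2}g),\qquad\Theta=\cosh^{-2}(n^{-3/2}g).
\]
Then $|\hat g|\le n^{3/2}$ and $\nabla_x\hat g=\Theta\zeta^\Lambda_x$. By Markov's inequality, $E\Theta\ge c_0>0$.

For $n\le k<n+\ell$, let $\cG_k$ be generated by $(\eta_z)_{|z|\le k}$, and put $F_k=E[\hat g\,|\,\cG_k]$. We insert $F_k$ in \eqref{eq:orth} and average over $k$. The formulas for derivatives of $F_k$ below are immediate when $\hat g\in\cC_\Lambda$, and they extend to our $\hat g$ by Lemma \ref{lem:core}.

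\emph{Step 2: interior bonds.} For $-k\le x<k$ we have $\nabla_xF_k=E[\Theta\zeta_x\,|\,\cG_k]\in L^2(a_x\nu)$. Hence
\[
E[a_x\zeta_x\nabla_xF_k]=E\big[\Theta a_x\zeta_xE[\zeta_x\,|\,\cG_k]\big].
\]
By martingale convergence, $E[\zeta_x\,|\,\cG_k]-\zeta_x\to0$ in $L^2(a_x\nu)$ as $k-|x|\to\infty$. By the ergodic theorem, the average of $a_x\zeta_x^2$ over these bonds tends to $1$ in $L^1$. So the interior bonds contribute $2k(E\Theta+o(1))\ge2c_0n-o(n)$.

\emph{Step 3: boundary bonds.} We treat the bond $k$; the bond $-k-1$ is handled in the same way. Let $R=(n+\ell,n+2\ell]$ and
\[
v=\sum_{z\in R}\frac{\eta_z}{S_R}\partial_z,\qquad Y=1-\frac{\gamma\ell-1}{S_R},\qquad\text{so that}\quad EY^2=\frac1{\gamma\ell-2}.
\]
Integration by parts in the variable $S_R$ gives
\begin{equation}\label{eq:bdry}
\nabla_kF_k=-\partial_kF_k=E[(v-\partial_k)\hat g\,|\,\cG_k]-E[\hat gY\,|\,\cG_k].
\end{equation}
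The field $v-\partial_k$ is a combination of the $\nabla_w$, $k\le w<n+2\ell$, with coefficients in $[0,1]$. For each such $w$,
\[
E\big[a_kE[|\zeta_w|\,|\,\cG_k]^2\big]\le E\Big[E[a_k|\cG_k]\;E[a_w^{-1}|\cG_k]\;E[a_w\zeta_w^2|\cG_k]\Big]\le C .
\]
Indeed, for $w=k$ the product of the first two factors is bounded by \eqref{eq:A2}. For $w>k$ the first factor is bounded and the second is constant. So the first term of \eqref{eq:bdry} has norm at most $C\ell$ in $L^2(a_k\nu)$, and it contributes at most $C\ell$. The second term is bounded. In particular $F_k$ is allowed in \eqref{eq:orth}.

The variable $Y$ is independent of $\cG_{n+\ell}$. After averaging over $k$, the second term therefore contributes at most
\[
n^{3/2}\,E|Y|\;E\Big|\frac1\ell\sum_kE[a_k\zeta_k\,|\,\cG_k]\Big| .
\]
Let $J=E[a_0\zeta\,|\,\eta_z,z\le0]$, which has mean zero. Martingale convergence gives $E[a_k\zeta_k|\cG_k]-\tau_kJ\to0$ in $L^1$. By the ergodic theorem the last factor tends to zero. The whole expression is thus $o(n^{3/2}\ell^{-1/2})=o(n)$.

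We have shown that $2c_0n\le C\ell+o(n)$. This is false if $A$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dual}]
By \eqref{eq:pair} with $c=0$, we have $E_\rho[a_0^{-1}]^{-1}\le\sigma(\rho)\le E_\rho[a_0]$. This gives the power bounds. The right side of \eqref{eq:thomson} is the squared distance from $1$ to $\cZ$ in $L^2(a_0^{-1}\nu_\rho)$. By duality it is the supremum of $(E_\rho\zeta)^2/E_\rho[a_0\zeta^2]$ over closed $\zeta\neq0$. By Proposition \ref{prop:closed}, this equals $1/\sigma(\rho)$. Finally, both $\sigma$ and $1/\sigma$ are infima of continuous functions of $\rho$. Both are thus upper semicontinuous, so $\sigma$ is continuous.
\end{proof}

\section{Approximation by smooth paths}\label{sec:approx}

Until Section \ref{sec:end} we take $\rho_*\equiv\gamma$, so that $\mu_N=\nu$. The initial cost in \eqref{eq:rate} is then $\cS(\pi_0)$, where
\[
\cS(\pi_t)=\pi_t([0,1])-\gamma-\gamma\int_0^1\log\frac{\rho(t,u)}\gamma\,du\in[0,\infty].
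\]
A path is called \emph{smooth} if its total mass is constant and $\pi_t=\rho(t,u)du$ with $\rho$ positive and $C^\infty$ on $[0,T]\times[0,1]$.

\begin{prop}\label{prop:dense}
Every admissible path satisfies
\begin{equation}\label{eq:sym}
I(\pi)=\tfrac12\big(\cS(\pi_0)+\cS(\pi_T)\big)+\tfrac14\big(\cK(\pi)+\cE(\pi)\big).
\end{equation}
If $I(\pi)<\infty$, there are smooth paths $\pi^k\to\pi$ with $I(\pi^k)\to I(\pi)$.
\end{prop}

\begin{proof}
Put $\mathcal B=\iint j\,\partial_u\beta$, so that $I=\cS(\pi_0)+\frac14(\cK+\cE)-\frac12\mathcal B$. For smooth paths, integration by parts gives $\cS(\pi_T)=\cS(\pi_0)-\mathcal B$. It therefore suffices to approximate $\pi$ by smooth paths in such a way that $\cK$, $\cE$, $\mathcal B$, $\cS(\pi_0)$ and $\cS(\pi_T)$ all converge.

\emph{Step 1: a lower bound on the density.} Replace $\pi_t$ by $\pi_t+\delta\,du$. This leaves $j$ unchanged and replaces $\beta$ by $\gamma\beta/(\gamma+\delta\beta)$. So $\partial_u\beta$ is multiplied by $\rho^2/(\rho+\delta)^2$. By the power bounds on $\sigma$, the integrands of $\cK,\cE,\mathcal B$ are dominated by constant multiples of the original ones in absolute value. These integrals thus converge as $\delta\to0$, and $\cS$ converges by monotone convergence. We may now assume that $\pi_t\ge\delta_0du$ for all $t$.

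\emph{Step 2: the mass coordinate.} Let $M$ be the total mass and $h(t,u)=\pi_t([0,u])$. For $z\in[0,M]$ put
\[
X(t,z)=\big|\{u\in[0,1]:h(t,u)\le z\}\big|,\qquad w=\partial_zX .
\]
The map $X(t,\cdot)$ is Lipschitz, with $0\le w\le1/\delta_0$, and it pushes Lebesgue measure forward to $\pi_t$. Also $X$ is jointly continuous. For every $t$ we have $w=1/\rho(t,X)$ a.e.\ on $\{w>0\}$. Hence
\begin{equation}\label{eq:entL}
-\int_0^1\log\rho\,du=\int_0^Mw\log w\,dz .
\end{equation}
For a.e.\ $t$, \eqref{eq:constraint} gives $\gamma w=\beta(t,X)$. So $w$ is absolutely continuous in $z$, with $\gamma\partial_zw=\partial_u\beta(t,X)\,w$.

For a test function $\psi$ we have $\int\psi X\,dz=\int_0^1\int_{h(t,u)}^M\psi\,dz\,du$. The time derivative of this expression is $\int\psi(h)j\,du=\int\psi(z)j(t,X)w\,dz$, because $h(t,X)=z$ where $w>0$. Thus $\partial_tX=j(t,X)\,w$. Both $\partial_tX$ and $\partial_zw$ vanish a.e.\ on $\{w=0\}$, and
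\begin{equation}\label{eq:lag}
\cK=\iint\frac{(\partial_tX)^2}{w\,\sigma(1/w)},\qquad
\cE=\gamma^2\iint\frac{\sigma(1/w)}w(\partial_zw)^2,\qquad
\mathcal B=\gamma\iint\frac{\partial_tX\,\partial_zw}w ,
\end{equation}
with integrals over $\{w>0\}$.

\emph{Step 3: an upper bound on the density.} Replace $X$ by $(X+\delta z)/(1+\delta M)$. The three weights in \eqref{eq:lag} are continuous, and comparable to the decreasing functions $w^{-\theta}$, $w^{\theta-2}$ and $w^{-1}$. So \eqref{eq:entL} and \eqref{eq:lag} converge as $\delta\to0$, by dominated convergence. We may now assume that $w$ lies between two positive constants and that $\partial_tX,\partial_zw\in L^2$.

\emph{Step 4: mollification.} Extend $X$ by $X(t,-z)=-X(t,z)$ and $X(t,2M-z)=2-X(t,z)$, and evenly across $t=0$ and $t=T$. Mollify with even kernels, first in $z$ and then, on a much smaller scale, in $t$. This preserves the boundary values $0$ and $1$ and the bounds on $w$, so it produces smooth paths. The function $X$ converges uniformly, and $\partial_tX$ and $\partial_zw$ converge in $L^2$. The function $w$ converges in measure, both in space-time and at $t=0,T$. Hence the paths converge, and so do \eqref{eq:entL} and \eqref{eq:lag}.
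\end{proof}

\section{Proof of Theorem \ref{thm:ldp}}\label{sec:proof}

Let $\PP_N$ be the law on $[0,T]$ of the process started from $\nu$. It is invariant under time reversal. Put $J_x=\sum_{y>x}\eta_y$, so that $\nabla_yJ_x=\mathbf 1_{x=y}$. Under $\PP_N$,
\begin{equation}\label{eq:sde}
dJ_x=-N^2(\nabla_x^*a_x)\,dt+N\sqrt{2a_x}\,dB_x ,
\end{equation}
with independent Brownian motions $B_x$. Write $\Ent f=\int f\log f\,d\nu$. With $\mathsf B(\pi,\delta)$ a ball in $C([0,T],\cM)$, define
\[
\underline I(\pi)=\lim_{\delta\to0}\liminf_{N\to\infty}\Big(-\frac1N\log\PP_N\big(\pi^N\in\mathsf B(\pi,\delta)\big)\Big),
\]
and define $\overline I\ge\underline I$ in the same way with $\limsup$. We prove exponential tightness, then $I\le\underline I$, and then $\overline I\le I$.

\subsection{Exponential tightness}
Let $G\in C^1([0,1])$. Let $\mathsf m$ and $\hat{\mathsf m}$ be the martingale parts of $\pi^N_t(G)$ and of $\pi^N_{T-t}(G)$. As in \cite{LZ}, the drifts cancel:
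\[
2\big(\pi_t^N(G)-\pi_s^N(G)\big)=(\mathsf m_t-\mathsf m_s)-(\hat{\mathsf m}_{T-s}-\hat{\mathsf m}_{T-t}).
\]
The mass $\pi^N_t([0,1])$ is constant, and it exceeds $A\ge1$ with probability at most $(2^\gamma e^{-A/2})^N$. Otherwise both brackets grow at rate at most $C_GN^{-2}\sum_xa_x\le C_GA/N$. By the exponential martingale inequality,
\[
\PP_N\Big(\pi_0^N([0,1])\le A,\ \sup_{|t-s|\le\delta}|\pi^N_t(G)-\pi_s^N(G)|>\epsilon\Big)\le\frac C\delta\exp\Big(-\frac{N\epsilon^2}{C_GA\delta}\Big)
\]
for $\delta\le1$. Applying this to a countable dense family of $G$ and using the Arzel\`a--Ascoli theorem gives exponential tightness.

\subsection{Integration by parts for the conditioned process}
Fix $\pi$ with $\underline I(\pi)<\infty$. Along a subsequence there are $\delta_N\to0$ such that the laws $\QQ_N=\PP_N(\,\cdot\,|\,\pi^N\in\mathsf B(\pi,\delta_N))$ satisfy
\[
N^{-1}H(\QQ_N|\PP_N)\to\underline I(\pi),
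\]
where $H$ is relative entropy. We write $\EE$ for expectation under $\QQ_N$, and we pass to further subsequences without comment.

For continuous $G$, the convergence $\pi^N_t(G)\to\pi_t(G)$ is uniform in $t$ and on the conditioning event. In particular $\sum_x\eta_x\le CN$ there. The law of $\eta(t)$ has a density $f_t$ with respect to $\nu$, bounded by a constant that depends on $N$. Apply the entropy inequality to $\sum_x(1-b(x/N))\eta_x$, with $b>0$ continuous. It gives
\begin{equation}\label{eq:static}
\liminf_N\frac{\Ent f_t}N\ge\sup_b\Big\{\pi_t(1-b)+\gamma\int_0^1\log b\,du\Big\}=\cS(\pi_t).
\end{equation}
So $\cS(\pi_t)<\infty$ and $\rho(t,\cdot)>0$ a.e., for every $t$. Consequently $\min_t\pi_t(g)>0$ for every continuous $g\ge0$ that is not identically zero.

For random variables $Y_x(t)$ put
\[
\av Y=\int_0^T\frac1N\sum_{x=1}^{N-1}\EE[Y_x(t)]\,dt .
\]
Inside the brackets, a function $G$ on $[0,T]\times[0,1]$ stands for $G(t,x/N)$. A local function $\Psi$ stands for $\tau_x\Psi(\eta(t))$, with $\eta$ extended by $1$ outside the chain. We call $G\mapsto\av{GY}$ \emph{the measure of $Y$}.

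\begin{lemma}\label{lem:ibp}
There are processes $Z_x(t)$ and $W_x(t)$ such that
\begin{equation}\label{eq:split}
H(\QQ_N|\PP_N)\ge\tfrac12(\Ent f_0+\Ent f_T)+\tfrac N4\av{aZ^2+W^2/a},
\end{equation}
and, for a.e.\ $t$,
\begin{align}
\EE[\nabla_x^*\Phi]&=-N^{-1}\EE[\Phi Z_x],\label{eq:Z}\\
\frac d{dt}\EE[F]&=N\sum_x\EE[W_x\nabla_xF].\label{eq:W}
\end{align}
Here $\Phi$ and $F$ are smooth on $\mathscr X_N$. We require $\Phi$, $F$ and all $\nabla_yF$ to be bounded on the conditioning event, and $\nabla_x\Phi$ to be integrable for $dt\otimes\QQ_N$. The map $t\mapsto\EE[F]$ is absolutely continuous.
\end{lemma}

\begin{proof}
We use Girsanov's theorem for laws of finite entropy \cite{Fo}, conditionally on $\eta(0)$. Under $\QQ_N$, equation \eqref{eq:sde} acquires an adapted drift $Nb_x^+$, and
\[
H(\QQ_N|\PP_N)\ge\Ent f_0+\tfrac N4\av{(b^+)^2/a}.
\]
The same holds for the reversed process, with $f_T$ in place of $f_0$ and a drift $Nb_x^-$, which we index by the original time. Define $Z_x$ and $W_x$ by $b_x^\pm=\pm W_x-a_xZ_x$. Averaging the two inequalities gives \eqref{eq:split}.

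Let $\Phi\in C_c^\infty(\mathscr X_N)$. The Stratonovich integral $\int_s^t\Phi\circ dJ_x$ is a limit of trapezoidal sums, so it changes sign under time reversal. Computing its mean in the two directions of time gives
\[
\pm\,\EE\int_s^t\Phi\circ dJ_x=\int_s^t\EE\big[-N^2\nabla_x^*(a_x\Phi)+N\Phi b_x^\pm\big]\,dr .
\]
The sum of these identities is \eqref{eq:Z} for $a_x\Phi$, which is an arbitrary element of $C_c^\infty(\mathscr X_N)$. Their difference, with $\Phi=\nabla_xF$ and the chain rule, gives \eqref{eq:W} for $F\in C_c^\infty(\mathscr X_N)$.

For general $\Phi$ and $F$, multiply by the cutoffs $\chi_k$ of \eqref{eq:cutoff}. Since $f_t$ is bounded, \eqref{eq:mom} and \eqref{eq:split} show that $|Z_x|$, $|W_x|$, $1/\eta_y$ and $|W_x|/\eta_y$ are integrable for $y=x,x+1$. So the terms containing $\nabla_x\chi_k$ are $O(1/k)$, and the others converge by dominated convergence.
\end{proof}

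\subsection{Local equilibrium and the singular part}

\begin{lemma}\label{lem:loc}
For a.e.\ $t$ there is an absolutely continuous $\beta(t,\cdot)\ge0$ satisfying \eqref{eq:constraint}. The measure of $Z$ has bounded total variation and converges to $\partial_u\beta\,du\,dt$. For continuous $G$ and bounded continuous local $\Psi$,
\begin{equation}\label{eq:loc}
\av{G\,a^{\pm1}\Psi}\longrightarrow\iint G\,E_{\rho(t,u)}[a_0^{\pm1}\Psi]\,du\,dt .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: comparison of a site with a block.} Let $\Delta\subset[0,1]$ be a closed interval, and let $g\ge0$ be continuous, nonzero and supported in $\Delta$. With $g_y=g(y/N)$, put
\[
v=\frac{\sum_yg_y\eta_y\partial_y}{\sum_yg_y\eta_y},\qquad
\beta_t[g]=\frac{\gamma\int g\,du}{\pi_t(g)},\qquad
\mathscr D_x=\partial_x+\frac{\gamma-1}{\eta_x}.
\]
If $x/N\in\Delta$, then $\partial_x-v=\sum_wk_w\nabla_w$, where $|k_w|\le1$ and only bonds with $w/N\in\Delta$ occur. For smooth $\Psi$, a direct computation gives
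\[
\sum_w\nabla_w^*(k_w\Psi)=-\mathscr D_x\Psi+v\Psi+\Big(\frac{\gamma\sum g_y}{\sum g_y\eta_y}-\frac{\sum g_y^2\eta_y}{(\sum g_y\eta_y)^2}\Big)\Psi .
\]
On the conditioning event the last bracket is $\beta_t[g]+o(1)$. Now let $\Psi=1$, or let $\Psi\in\cC_\Lambda$ with $0\in\Lambda$ and $x+\Lambda$ inside the chain. Then $v\tau_x\Psi=O(1/N)$, and \eqref{eq:Z} yields
\begin{equation}\label{eq:key}
\big|\EE[\tau_x\mathscr D_0\Psi]-\beta_t[g]\,\EE[\tau_x\Psi]\big|\le\frac{\|\Psi\|_\infty}N\sum_{w/N\in\Delta}\EE|Z_w|+o(1),
\end{equation}
uniformly in $x$ and in a.e.\ $t$. In particular, $\Psi=g=1$ gives
\begin{equation}\label{eq:inv}
(\gamma-1)\EE[1/\eta_x]\le C+\frac1N\sum_w\EE|Z_w| .
\end{equation}

\emph{Step 2: integrability.} Put $s_x=\eta_x+\eta_{x+1}$ and $\alpha_x=s_x^{1+\theta}/(\eta_x\eta_{x+1})$, which is comparable to $1/a_x$. The function $\Phi=s_x^{\theta-1}(\eta_{x+1}-\eta_x)$ satisfies
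\[
\nabla_x^*\Phi=(\gamma-1)\alpha_x-(4\gamma-2)s_x^{\theta-1},\qquad|\Phi|\le s_x^\theta\le CN^\theta .
\]
Hence \eqref{eq:Z} gives
\begin{equation}\label{eq:hardy}
\big|(\gamma-1)\EE\alpha_x-(4\gamma-2)\EE s_x^{\theta-1}\big|\le CN^{\theta-1}\EE|Z_x| .
\end{equation}
By \eqref{eq:split}, $\av{aZ^2}\le C$. Using \eqref{eq:hardy}, the bound $s_x^{\theta-1}\le1+1/\eta_x$ and \eqref{eq:inv}, we obtain
\[
\av{|Z|}^2\le C\av\alpha\le C(1+\av{|Z|}).
\]
These quantities are finite for each $N$. Therefore
\begin{equation}\label{eq:bounds}
\av{|Z|}+\av{1/\eta}+\av\alpha\le C .
\end{equation}
For continuous $0\le G\le1$, \eqref{eq:hardy} and H\"older's inequality now give
\[
\av{G|Z|}^2\le C\av{G\alpha}\le C\av G^\theta+o(1).
\]
So the measure of $|Z|$ converges to an absolutely continuous measure $z(t,u)\,du\,dt$.

\emph{Step 3: the inverse temperature.} By \eqref{eq:inv}, the measure of $(\gamma-1)/\eta$ also has an absolutely continuous limit. Call its density $\beta$. With $\Phi=1$, \eqref{eq:Z} reads
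\[
N(\gamma-1)\EE[1/\eta_{x+1}-1/\eta_x]=\EE Z_x .
\]
Thus the measure of $Z$ converges to $\partial_u\beta$, and $|\partial_u\beta|\le z$. For a.e.\ $t$ we may take $\beta(t,\cdot)$ absolutely continuous.

Integrate \eqref{eq:key} with $\Psi=1$ against test functions and pass to the limit. Using a countable family of pairs $(g,\Delta)$ and then continuity, we get, for a.e.\ $t$,
\begin{equation}\label{eq:block}
|\beta(t,u)-\beta_t[g]|\le\int_\Delta z(t,u')\,du'\qquad\text{for all such }g,\Delta\text{ and all }u\in\Delta .
\end{equation}
Integration against $g\,d\pi_t$ gives $|\pi_t(\beta g)-\gamma\int g|\le\pi_t(g)\int_\Delta z$. Decompose an arbitrary $g\ge0$ by finer and finer partitions of unity. Since $z(t,\cdot)\in L^1$, this proves \eqref{eq:constraint}.

\emph{Step 4: the local law.} We have $\av{\eta+1/\eta}\le C$. So the measures $(G,\Psi)\mapsto\av{G\Psi}$ on $[0,T]\times[0,1]\times(0,\infty)^{\mathbb Z}$ are tight. Their limit has the form $dt\,du\,P_{t,u}(d\eta)$, with $P_{t,u}$ shift invariant. Pass to the limit in \eqref{eq:key}, shrink $\Delta$ to $u$ through a countable family, and use \eqref{eq:block}. For a.e.\ $(t,u)$ we find
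\[
P_{t,u}[\mathscr D_0\Psi]=\beta(t,u)\,P_{t,u}[\Psi]\qquad(\Psi\in\cC_\Lambda,\ 0\in\Lambda).
\]
Thus the marginal on $\Lambda$, divided by $\eta_0^{\gamma-1}e^{-\beta\eta_0}$, has zero derivative in $\eta_0$. So $\eta_0$ is gamma distributed with rate $\beta=\gamma/\rho$, and it is independent of the other coordinates. By shift invariance, $P_{t,u}=\nu_{\rho(t,u)}$.

It remains to check uniform integrability in \eqref{eq:loc}. For $a$ it follows from $a_x\le K\eta_x^{1-\theta}$. By \eqref{eq:bounds}, $s^{\theta-1}$ is uniformly integrable too. So \eqref{eq:hardy} gives
\[
\av\alpha\longrightarrow\frac{4\gamma-2}{\gamma-1}\iint E_\rho[s_0^{\theta-1}]=\iint E_\rho[\alpha_0].
\]
The equality holds because $\eta_0/s_0$ has law $\mathrm{Beta}(\gamma,\gamma)$ and is independent of $s_0$. Weak convergence and convergence of the integrals of $\alpha\ge0$ imply that $\alpha$ is uniformly integrable. Hence so is $1/a$.
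\end{proof}

\subsection{The upper bound}
For continuous $0\le G\le1$ we have $\av{G|W|}^2\le C\av{Ga}\le C\av G^\theta$. So the measure of $W$ converges to $j\,du\,dt$ for some $j\in L^1$. Taking $F=\pi^N(G)$ with $G\in C^1([0,1])$ in \eqref{eq:W} gives the continuity equation in Definition \ref{def:adm}(ii).

Now let $G$ be smooth with compact support in $(0,T)\times(0,1)$. We claim that, for $F\in\cC$ and $c\in\cZ$,
\begin{equation}\label{eq:tests}
\av{GW(1+\dd F)}\to\iint Gj,\qquad\av{GZ(1+c)}\to\iint G\,\partial_u\beta .
\end{equation}
For the first limit, apply \eqref{eq:W} to $\tau_zF$, multiply by $N^{-2}G(t,z/N)$, sum over $z$, and integrate by parts in time. This gives $\av{GW\dd F}=O(1/N)$. For the second, let $c$ be as in \eqref{eq:cycle}. Since the adjoints commute, \eqref{eq:Z} gives
\[
\EE[Z_{x+z}\,\tau_z\nabla_y^*\Phi]=\EE[Z_{y+z}\,\tau_z\nabla_x^*\Phi].
\]
Summing against $G(t,z/N)$ and using \eqref{eq:bounds} yields $\av{GZc}=O(1/N)$. This proves \eqref{eq:tests}.

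Let $\mathfrak e$ and $\mathfrak k$ be the densities of the absolutely continuous parts of the limits of the measures of $aZ^2$ and $W^2/a$. For $q\in\R$,
\[
aZ^2\ge2qZ(1+c)-q^2\frac{(1+c)^2}a,\qquad
\frac{W^2}a\ge2qW(1+\dd F)-q^2a(1+\dd F)^2 .
\]
By \eqref{eq:loc} and \eqref{eq:tests}, almost everywhere,
\[
\mathfrak e\ge2q\,\partial_u\beta-q^2E_\rho[a_0^{-1}(1+c)^2],\qquad
\mathfrak k\ge2qj-q^2E_\rho[a_0(1+\dd F)^2].
\]
By continuity in $\rho$, countably many $F$ and $c$ give the infima \eqref{eq:dirichlet} and \eqref{eq:thomson} for all $\rho$ at once. Optimizing over these and over rational $q$, we obtain
\[
\mathfrak e\ge\sigma(\rho)(\partial_u\beta)^2,\qquad\mathfrak k\ge j^2/\sigma(\rho).
\]
Hence $\pi$ is admissible. Now \eqref{eq:split}, \eqref{eq:static} and \eqref{eq:sym} give $\underline I(\pi)\ge I(\pi)$.

\subsection{The lower bound}
The function $\overline I$ is lower semicontinuous by its definition. By Proposition \ref{prop:dense}, it suffices to prove $\overline I(\pi)\le I(\pi)$ for a smooth path $\pi$. Let $M$ be its mass. In this subsection $f_t$, $Z_x$ and $W_x$ denote new, explicit functions of $(t,\eta)$, and $E_{f_t}$ is expectation under $f_t\nu$.

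Fix $\delta>0$. By Theorem \ref{thm:dual} and compactness, there is a finite smooth partition of unity $(\psi_i)$ on $[0,T]\times[0,1]$, with $F_i\in\cC$ and $c_i\in\cZ$ that are optimal up to $\delta$ on the support of $\psi_i$. Put $F_{t,u}=\sum_i\psi_iF_i$ and $c_{t,u}=\sum_i\psi_ic_i$. By convexity, with $\rho=\rho(t,u)$,
\begin{equation}\label{eq:opt}
E_\rho[a_0(1+\dd F_{t,u})^2]\le\sigma(\rho)+\delta,\qquad
E_\rho[a_0^{-1}(1+c_{t,u})^2]\le\sigma(\rho)^{-1}+\delta .
\end{equation}
Sums of translates below include only those that fit inside the chain.

\emph{Step 1: an exact transport.} Write $\rho_x=\rho(t,x/N)$ and $\beta_x=\gamma/\rho_x$, and let $S=\sum_x\eta_x$. Let $q(S)$ be a probability density with respect to $\nu$, proportional to $\chi(S-NM)$ for a fixed nonzero $0\le\chi\in C_c^\infty(0,1)$. Take $S$ with the resulting law and, independently, $\xi$ with law $\nu$. The random curve
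\[
\eta_x(t)=S\,\frac{\rho_x\xi_x}{\sum_y\rho_y\xi_y}
\]
has at time $t$ the density
\[
f_t^0=q(S)\prod_x\beta_x^\gamma\;\Big(\frac1S\sum_x\beta_x\eta_x\Big)^{-\gamma N}
\]
with respect to $\nu$. It follows the vector field
\[
\mathscr V=\sum_x(r_x-\bar r)\eta_x\partial_x=N\sum_xW_x^0\nabla_x,\qquad
W^0_x=-\frac1N\sum_{y\le x}(r_y-\bar r)\eta_y ,
\]
where $r_x=\partial_t\log\rho_x$ and $\bar r=S^{-1}\sum_xr_x\eta_x$.

Under $f_t^0\nu$, the configuration consists of independent gamma variables with means $\rho_x$, multiplied by a common factor. This factor tends to $1$ in probability, and its moments of any fixed positive or negative order are bounded for large $N$. So the law of large numbers applies to empirical averages. In particular $\pi^N\to\pi_t$ and $W^0_x-j(t,x/N)\to0$ in probability. By \eqref{eq:mom}, $a_x+1/a_x$ is bounded in $L^p$ for some $p>1$.

\emph{Step 2: correction of the density.} Put
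\[
A=\frac1N\sum_y\partial_u\beta(t,y/N)\,\tau_yF_{t,y/N},\qquad
f_t=\frac{e^{-A}f_t^0}{\int e^{-A}f_t^0\,d\nu},\qquad Z_x=-N\nabla_x\log f_t .
\]
The variables $A$ and $(\partial_t+\mathscr V)A$ are uniformly bounded, and for each $t$ they converge in probability to constants. So $f_t/f_t^0$ is bounded and tends to $1$ in probability, and the limits and moment bounds of Step 1 hold under $f_t\nu$. The formula for $f_0^0$ gives
\begin{equation}\label{eq:ent0}
\frac{\Ent f_0}N\to\Big(M-\gamma-\gamma\log\frac M\gamma\Big)+\gamma\int_0^1\log\beta(0,u)\,du-\gamma\log\frac\gamma M=\cS(\pi_0).
\end{equation}
For $\Psi\in C_c^\infty(\mathscr X_N)$, differentiation along the random curve gives
\begin{equation}\label{eq:cont}
\int\Psi\,\partial_tf_t\,d\nu=N\sum_xE_{f_t}[W^0_x\nabla_x\Psi]+E_{f_t}[R\Psi],
\end{equation}
where $R=E_{f_t}[(\partial_t+\mathscr V)A]-(\partial_t+\mathscr V)A$. Thus $\int_0^TE_{f_t}|R|\,dt\to0$.

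\emph{Step 3: correction of the current.} Consider a cycle $c$ as in \eqref{eq:cycle} and a smooth weight $G$. For each $z$, place the currents
\[
G(t,z/N)\,f_t^{-1}\nabla^*_{y+z}(f_t\tau_z\Phi)\quad\text{and}\quad-G(t,z/N)\,f_t^{-1}\nabla^*_{x+z}(f_t\tau_z\Phi)
\]
on the bonds $x+z$ and $y+z$, respectively. Since the adjoints commute, the resulting field $W^1$ satisfies $\sum_w\nabla_w^*(f_tW_w^1)=0$. We have $f_t^{-1}\nabla_w^*(f_t\Phi)=\nabla_w^*\Phi+N^{-1}Z_w\Phi$, and $Z_w$ is bounded. So $W_w^1=G(t,w/N)\tau_wc+O(1/N)$ away from the ends of the chain.

Do this for each $c_i$ with $G=\psi_ij$, and add the results to $W^0$. The sum $W$ still satisfies \eqref{eq:cont}. The functions $Z_x$ and $W_x$ are uniformly bounded on $\{f_t>0\}$. As $x/N\to u\in(0,1)$, the law of $\tau_x\eta$ tends to $\nu_{\rho(t,u)}$, and
\[
Z_x-\partial_u\beta\,(1+\tau_x\dd F_{t,u})\to0,\qquad W_x-j\,(1+\tau_xc_{t,u})\to0
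\]
in probability. Expand the square below, using \eqref{eq:pair} for the cross term and \eqref{eq:opt} for the other two. We get
\begin{equation}\label{eq:cost}
\limsup_N\int_0^T\frac1N\sum_xE_{f_t}\Big[\frac{(W_x-a_xZ_x)^2}{4a_x}\Big]dt\le I(\pi)-\cS(\pi_0)+C_\pi\delta .
\end{equation}

\emph{Step 4: the Hamilton--Jacobi inequality.} For $\lambda>0$ let $\mathsf V_t(\eta)=\lambda\,d(\pi^N(\eta),\pi_t)$. Let $\varphi_t(\eta)$ be the expectation of $\exp(-N\int_t^T\mathsf V_s(\eta(s))ds)$ for the original process, given $\eta(t)=\eta$. By the Feynman--Kac formula and $L^2$ maximal regularity,
\[
\partial_t\varphi+N^2L_N\varphi=N\mathsf V\varphi\quad\text{in }L^2(dt\otimes\nu),\qquad\varphi_T=1 .
\]
The function $U=\log\varphi$ satisfies $|U|\le C\lambda N$. For a.e.\ $t$, both $U_t$ and $f_t/\varphi_t$ are bounded with finite Dirichlet form. By Lemma \ref{lem:core}, we may test the equation against $f_t/\varphi_t$ and take $\Psi=U_t$ in \eqref{eq:cont}. This gives
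\begin{align*}
\frac d{dt}E_{f_t}[U_t]&=\sum_xE_{f_t}\big[(W_x-a_xZ_x)N\nabla_xU-a_x(N\nabla_xU)^2\big]+E_{f_t}[N\mathsf V+RU]\\
&\le\sum_xE_{f_t}\Big[\frac{(W_x-a_xZ_x)^2}{4a_x}\Big]+NE_{f_t}\big[\mathsf V+C\lambda|R|\big].
\end{align*}
The time integral of the last term is $o(N)$. Also $U_T=0$, and Jensen's inequality gives $\log\int\varphi_0\,d\nu\ge E_{f_0}[U_0]-\Ent f_0$. Using \eqref{eq:ent0} and \eqref{eq:cost}, and then letting $\delta\to0$, we obtain
\[
\liminf_N\frac1N\log\int\exp\Big(-N\lambda\int_0^Td(\pi^N_t,\pi_t)\,dt\Big)d\PP_N\ge-I(\pi).
\]
This holds for every $\lambda$. Hence, for each $\epsilon>0$, the event $\{\int_0^Td(\pi^N_t,\pi_t)dt<\epsilon\}$ has probability at least $e^{-NI(\pi)-o(N)}$. By exponential tightness, the same is true of its intersection with a suitable compact set that does not depend on $\epsilon$. For small $\epsilon$, this intersection lies in any given ball around $\pi$. Therefore $\overline I(\pi)\le I(\pi)$.

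\subsection{Conclusion}\label{sec:end}
We have shown that $\underline I=\overline I=I$. With exponential tightness, this gives the LDP and the compactness of the level sets when $\rho_*\equiv\gamma$; see \cite[Theorem 4.1.11 and Lemma 1.2.18]{DZ}. For general $\rho_*$,
\[
\frac{d\mu_N}{d\nu}=\exp\Big(N\pi_0^N(1-\beta_*)+\gamma\sum_x\log\beta_*(x/N)\Big).
\]
The map $\pi\mapsto\pi_0(1-\beta_*)$ is continuous. Since $\min\beta_*>0$, this density has $L^p(\nu)$ norm at most $e^{CN}$ for some $p>1$. So exponential tightness is preserved, and Varadhan's lemma and its converse apply \cite[Theorems 4.3.1 and 4.4.2]{DZ}. The rate function changes by $-\pi_0(1-\beta_*)-\gamma\int\log\beta_*\,du$, which gives \eqref{eq:rate}. \qed

\appendix

\section{Construction of the dynamics}\label{app:dyn}
Fix $\chi\in C_c^\infty(\R)$ with $0\le\chi\le1$ and $\chi=1$ near $0$. For a finite interval $\Lambda$ put
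\begin{equation}\label{eq:cutoff}
\chi_k=\prod_{z\in\Lambda}\chi(k^{-1}\log\eta_z)\in\cC_\Lambda,\qquad\text{so that}\quad\chi_k\to1,\quad|\partial_z\chi_k|\le\frac C{k\eta_z}.
\end{equation}
By \eqref{eq:mom}, $E[a_x(\nabla_x\chi_k)^2]\le Ck^{-2}$ for every bond $x$.

\begin{lemma}\label{lem:core}
Let $F$ be a bounded function of $(\eta_z)_{z\in\Lambda}$. Suppose that its weak derivatives $\nabla_xF$ belong to $L^2(a_x\nu)$ for $x$ in some set of bonds. Then there are uniformly bounded $F_k\in\cC_\Lambda$ such that $F_k\to F$ a.e., and $\nabla_xF_k\to\nabla_xF$ in $L^2(a_x\nu)$ for these bonds.
\end{lemma}

\begin{proof}
The functions $F\chi_k$ converge in the required sense. Each of them can be mollified. Indeed, $\nabla_x$ commutes with convolution, and $E[a_x\,|\,\eta_z,z\in\Lambda]$ lies between positive constants on compact sets.
\end{proof}

On each open simplex $\{\sum_x\eta_x=S\}$, the operator $L_N$ is smooth, elliptic and symmetric for the Dirichlet distribution. Equation \eqref{eq:sde} has a unique solution up to its exit time. The Dirichlet form of this minimal diffusion is the closure of $N^2\sum_xE^S[a_x(\nabla_xF)^2]$ on compactly supported smooth functions. The energies of the cutoffs \eqref{eq:cutoff} tend to zero on each simplex. So the diffusion is recurrent \cite[Theorem 1.6.3]{FOT}, and it never exits. Integration over $S$ gives reversibility for every $\nu_\rho$.

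\section{The path of zero cost}\label{app:zero}
A good rate function has a zero. Any zero of $I$ satisfies $\pi_0=\rho_*du$ and
\[
j=\sigma(\rho)\partial_u\beta=\partial_u\mathsf K(\beta),\qquad\mathsf K(\beta)=\int_0^\beta\sigma(\gamma/b)\,db .
\]
The chain rule is justified by applying it to $\mathsf K(\beta+\delta)$ and using dominated convergence.

Let $\pi$ and $\tilde\pi$ be two zeros, and put $h(t,u)=(\pi_t-\tilde\pi_t)([0,u])$. Then $h$ is bounded, $\partial_th\in L^1$, and the two masses agree. Hence
\[
\frac12\frac d{dt}\int_0^1h^2\,du=\int_{[0,1]}\big(\mathsf K(\beta)-\mathsf K(\tilde\beta)\big)\,d(\pi_t-\tilde\pi_t)\le0 .
\]
For the absolutely continuous parts, the sign comes from the monotonicity of $\rho\mapsto\mathsf K(\gamma/\rho)$. For the singular parts, it comes from \eqref{eq:constraint} and $\mathsf K\ge\mathsf K(0)=0$. Since $h(0,\cdot)=0$, the two paths coincide.

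\begin{thebibliography}{99}\small

\bibitem{BS} K.~Bannai and M.~Sasada. Varadhan's decomposition of shift-invariant closed $L^2$-forms for large scale interacting systems on the Euclidean lattice. arXiv:2111.08934.

\bibitem{MFT} L.~Bertini, A.~De Sole, D.~Gabrielli, G.~Jona-Lasinio and C.~Landim. Macroscopic fluctuation theory. \emph{Rev. Mod. Phys.} 87, 2015.

\bibitem{BFG} L.~Bertini, A.~Faggionato and D.~Gabrielli. Large deviation principles for nongradient weakly asymmetric stochastic lattice gases. \emph{Ann. Appl. Probab.} 23, 2013.

\bibitem{BGL} L.~Bertini, D.~Gabrielli and J.~L. Lebowitz. Large deviations for a stochastic model of heat flow. \emph{J. Stat. Phys.} 121, 2005.

\bibitem{BH} S.~G. Bobkov and C.~Houdr\'e. Isoperimetric constants for product probability measures. \emph{Ann. Probab.} 25, 1997.

\bibitem{BGSS} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond and S.~Simonella. Statistical dynamics of a hard sphere gas: fluctuating Boltzmann equation and large deviations. \emph{Ann. of Math.} 198, 2023.

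\bibitem{CLO} G.~Canestrari, C.~Liverani and S.~Olla. Heat equation from a deterministic dynamics. arXiv:2310.13338.

\bibitem{CS} C.~B. Croke and V.~A. Sharafutdinov. Spectral rigidity of a compact negatively curved manifold. \emph{Topology} 37, 1998.

\bibitem{DZ} A.~Dembo and O.~Zeitouni. \emph{Large Deviations Techniques and Applications}. Second edition, Springer, 1998.

\bibitem{DL} D.~Dolgopyat and C.~Liverani. Energy transfer in a fast-slow Hamiltonian system. \emph{Comm. Math. Phys.} 308, 2011.

\bibitem{DV} M.~D. Donsker and S.~R.~S. Varadhan. Large deviations from a hydrodynamic scaling limit. \emph{Comm. Pure Appl. Math.} 42, 1989.

\bibitem{Fa} M.~Fathi. A gradient flow approach to large deviations for diffusion processes. \emph{J. Math. Pures Appl.} 106, 2016.

\bibitem{Fo} H.~F\"ollmer. Time reversal on Wiener space. In \emph{Lecture Notes in Math.} 1158, Springer, 1986.

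\bibitem{FGHS} C.~Franceschini, P.~Gon\c calves, K.~Hayashi and M.~Sasada. Degree-preserving conservative processes and a unified approach for their hydrodynamics. arXiv:2604.03548.

\bibitem{FOT} M.~Fukushima, Y.~Oshima and M.~Takeda. \emph{Dirichlet Forms and Symmetric Markov Processes}. Second edition, de Gruyter, 2011.

\bibitem{FGW} T.~Funaki, C.~Gu and H.~Wang. Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process. arXiv:2404.12234.

\bibitem{He} D.~Heydecker. Pathological large deviations of the KMP process in dimension $d\ge2$. arXiv:2605.26652.

\bibitem{KL} C.~Kipnis and C.~Landim. \emph{Scaling Limits of Interacting Particle Systems}. Springer, 1999.

\bibitem{KOV} C.~Kipnis, S.~Olla and S.~R.~S. Varadhan. Hydrodynamics and large deviation for simple exclusion processes. \emph{Comm. Pure Appl. Math.} 42, 1989.

\bibitem{LOV} C.~Landim, S.~Olla and S.~R.~S. Varadhan. Finite-dimensional approximation of the self-diffusion coefficient for the exclusion process. \emph{Ann. Probab.} 30, 2002.

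\bibitem{Li} C.~Liverani. On contact Anosov flows. \emph{Ann. of Math.} 159, 2004.

\bibitem{LOS} C.~Liverani, S.~Olla and M.~Sasada. Diffusive scaling in energy Ginzburg--Landau dynamics. arXiv:1509.06116.

\bibitem{Lv} A.~N. Liv\v sic. Cohomology of dynamical systems. \emph{Math. USSR Izv.} 6, 1972.

\bibitem{LZ} T.~J. Lyons and W.~Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158, 1988.

\bibitem{Ma} M.~Mariani. A $\Gamma$-convergence approach to large deviations. \emph{Ann. Sc. Norm. Super. Pisa} 18, 2018.

\bibitem{Ol} S.~Olla. Role of conserved quantities in Fourier's law for diffusive mechanical systems. \emph{C. R. Physique} 20, 2019.

\bibitem{PRV} M.~A. Peletier, F.~Redig and K.~Vafayi. Large deviations in stochastic heat-conduction processes provide a gradient-flow structure for heat conduction. \emph{J. Math. Phys.} 55, 2014.

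\bibitem{Qu} J.~Quastel. Large deviations from a hydrodynamic scaling limit for a nongradient system. \emph{Ann. Probab.} 23, 1995.

\bibitem{Va} S.~R.~S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions II. In \emph{Pitman Res. Notes Math. Ser.} 283, Longman, 1993.

\end{thebibliography}
\end{document}
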